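# On Ergodicity of Diffusion Processes with Asymptotically Homogeneous Drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study diffusion processes on $\mathbb R^d$ whose drift is asymptotically homogeneous, for instance polynomial, and may point outwards in some directions. When the flow induced on the sphere at infinity is structurally stable, we decide, apart from borderline cases, whether the process is transient, null recurrent, polynomially ergodic or geometrically ergodic. We find the exact exponents of the polynomial rate in total variation and of the tail of the invariant measure. Both come from one variational formula involving entropy and Lyapunov exponents. In particular, we obtain a criterion for stabilization by noise in every dimension.

*Keywords:* diffusion process, noise-induced stabilization, sub-geometric ergodicity, topological pressure, total variation distance.

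## 1. Introduction

Whether a diffusion process approaches an equilibrium, and how quickly, is decided by its coefficients far from the origin. The classical tests, including the sub-geometric test of Lazić and Sandrić [LS21], replace the drift on each large sphere by its least favourable radial component. They are silent as soon as the drift pushes outwards along a single ray. In this article we give sharp answers for a natural class of drifts in which this happens. We consider
$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dB_t,\qquad X_0=x\in\mathbb R^d,\quad d\ge2,\tag{1.1}$$
where $B$ is a standard Brownian motion and $b,\sigma$ are smooth. Let $S$ be the unit sphere and $w(x)=(1+|x|^2)^{1/2}$. We assume that there are $\kappa\in\mathbb R$, $\nu\in(0,1]$ and a smooth $F:S\to\mathbb R^d$ such that, with $b_\infty(x)=|x|^\kappa F(x/|x|)$:

**(C1)** $|\partial^\alpha(b-b_\infty)(x)|=O(|x|^{\kappa-\nu-|\alpha|})$ as $|x|\to\infty$, for every multi-index $\alpha$;

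**(C2)** $\|\partial^\alpha\sigma(x)\|=O(|x|^{(1+\kappa)/2-\nu-|\alpha|})$ as $|x|\to\infty$, for every $\alpha$;

**(C3)** $\sigma\sigma^T\ge\gamma w^{-N}I$ for some $\gamma,N>0$.

A constant invertible $\sigma$ is allowed whenever $\kappa>-1$. Every polynomial drift of degree $\kappa$ satisfies (C1).

### 1.1. Structural properties of the model

Equation (1.1) has a unique strong solution up to its explosion time. We write $P_t$ for its semigroup and $\mathcal L$ for its generator. We shall also use the diffusion $Y$ with coefficients $\hat b=w^{1-\kappa}b$ and $\hat\sigma=w^{(1-\kappa)/2}\sigma$, whose generator is $\hat{\mathcal L}=w^{1-\kappa}\mathcal L$. Put $\hat b_\infty(y)=|y|F(y/|y|)$, a globally Lipschitz field. By (C1) and (C2),
$$|\partial^\alpha\hat b|+\|\partial^\alpha\hat\sigma\|\le C_\alpha w^{1-|\alpha|},\qquad |\hat b-\hat b_\infty|+\|\hat\sigma\|\le Cw^{1-\nu}.\tag{1.2}$$
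Thus $Y$ is non-explosive and is generated by a stochastic flow of smooth maps [Ku90]. The process $X$ is a time change of $Y$, with lifetime $\int_0^\infty w(Y_t)^{1-\kappa}dt$.

By (C3), both processes have smooth, strictly positive transition densities, and they are either both recurrent or both transient [Pi95]. When $X$ is non-explosive, it is therefore irreducible and aperiodic, and compact sets are petite.

### 1.2. Notation and preliminaries

Split $F$ into its radial and tangential parts,
$$a(\theta)=\langle F(\theta),\theta\rangle,\qquad v(\theta)=F(\theta)-a(\theta)\theta .$$
The flow $\phi_t$ of $v$ on $S$ is the *angular flow*. The flow of $\hat b_\infty$ is
$$\Phi_t(r\theta)=r\exp\Big(\int_0^ta(\phi_s\theta)\,ds\Big)\,\phi_t\theta .$$
For a $\phi$-invariant probability measure $\mu$, let $h(\mu)$ be the entropy of $\phi_1$. Let $\Lambda(\mu)$ be the integrated sum of the positive Lyapunov exponents, and let $\bar a(\mu)=\int a\,d\mu$. All three respect the ergodic decomposition, and $h\le\Lambda$ by Ruelle's inequality [KH95]. The central quantity of the article is
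$$p_*=\inf\Big\{\frac{\Lambda(\mu)-h(\mu)}{\bar a(\mu)}:\ \mu\text{ ergodic},\ \bar a(\mu)>0\Big\}\in[0,\infty].\tag{1.3}$$

Call a compact set $K\subseteq S$ *trapping* if it is non-empty and $\phi_t(K)\subseteq\operatorname{int}K$ for all $t>0$. For such $K$ and $p\in\mathbb R$ put
$$\mathcal P_K(p)=\sup\{h(\mu)-\Lambda(\mu)+p\,\bar a(\mu):\ \mu\text{ invariant},\ \mu(K)=1\},\qquad \mathcal P=\mathcal P_S .$$
We use two conditions on $F$.

**(T)** There are arbitrarily small $\lambda>0$ such that, for all $\theta\in S$ and all non-zero $\xi\in T_\theta S$,
$$\sup_{t\in\mathbb R}e^{\lambda t}|D\phi_t(\theta)^{-T}\xi|=\infty .$$

**(S)** $\mathcal P(p)<0$ for some $p>0$.

The function $\mathcal P$ is continuous and convex. It is non-positive on $[0,p_*)$ and positive on $(p_*,\infty)$. Hence (S) implies
$$p_*>0\quad\text{and}\quad\mathcal P(p)<0\ \text{ for all }p\in(0,p_*).\tag{1.4}$$

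For a matrix $A$ with singular values $s_i$, let $\omega(A)=\prod_i\max(1,s_i)$. This is the norm of $A$ on the full exterior algebra. It is submultiplicative and bounds every minor of $A$.

The matrices $M_t(\theta)=D\Phi_t(\theta)/|\Phi_t(\theta)|$ form a cocycle over $\phi_t$. They satisfy $M_t(\theta)\theta=\phi_t\theta$, and they induce $D\phi_t(\theta)$ on the quotient by the radial direction. So the Lyapunov exponents of $M$ are those of $\phi$ together with an extra zero, and
$$\Lambda(\mu)=\lim_{t\to\infty}\frac1t\int\ln\omega(M_t)\,d\mu .\tag{1.5}$$

Finally, we recall the Foster–Lyapunov criteria. Let $\mathcal V\in C^2(\mathbb R^d)$, $\mathcal V\ge1$, and let $\mathbb B$ be a closed ball. In (F2)–(F4), $X$ is assumed to be non-explosive.

- **(F1)** If $\mathcal V(x)\to\infty$ as $|x|\to\infty$ and $\mathcal{LV}\le C1_{\mathbb B}$, then $X$ is non-explosive and recurrent [MT93].
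- **(F2)** If $\mathcal{LV}\le-c\mathcal V^\alpha+C1_{\mathbb B}$ with $\alpha\in(0,1)$, then there is a unique invariant probability measure $\pi$, and $t^{\alpha/(1-\alpha)}\|\delta_xP_t-\pi\|_{\rm TV}\to0$ [DFG09, Theorems 3.2 and 3.4].
- **(F3)** If $\mathcal{LV}\le-c\mathcal V+C1_{\mathbb B}$, then there is a unique invariant probability measure $\pi$, and $\|\delta_xP_t-\pi\|_{\rm TV}\le C'\mathcal V(x)e^{-c't}$ [DMT95, Theorem 5.2].
- **(F4)** If $\mathcal{LV}\le-f+C$ with $f\ge0$, then $\int f\,d\pi\le C$ for every invariant probability measure $\pi$ [MT93, Theorem 4.3].

### 1.3. Main results

**Theorem 1.1.** *Assume (C1)–(C3), (T) and (S). Then $X$ is non-explosive and recurrent. Moreover:*

*(a) if $\kappa<1$ and $p_*<1-\kappa$, then $X$ is null recurrent;*

*(b) if $\kappa<1$ and $p_*>1-\kappa$, then $X$ has a unique invariant probability measure $\pi$, and*
$$\lim_{t\to\infty}\frac{\ln\|\delta_xP_t-\pi\|_{\rm TV}}{\ln t}=1-\frac{p_*}{1-\kappa},\qquad x\in\mathbb R^d;$$

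*(c) if $\kappa\ge1$, then $X$ is geometrically ergodic, uniformly in the starting point when $\kappa>1$.*

*In cases (b) and (c), the invariant probability measure satisfies*
$$\lim_{R\to\infty}\frac{\ln\pi(|x|\ge R)}{\ln R}=1-\kappa-p_* .$$

For $p_*=\infty$ both limits are $-\infty$. The exponents depend neither on $\sigma$ nor on the lower order terms of $b$.

The formula has a simple meaning. A fraction $e^{-(\Lambda-h)t}$ of the trajectories of $Y$ follows the statistics of $\mu$ for a time $t$, and meanwhile their radius is multiplied by $e^{\bar at}$. An excursion therefore reaches radius $R$ with probability about $R^{-p_*}$, and $X$ spends a time of about $R^{1-\kappa}$ there.

The proof ends with the Lyapunov inequality used in [LS21], but the Lyapunov function is not radial and we do not write it down. We fix the noise and estimate the Lebesgue measure of the starting points that follow a given itinerary. The variational principle for topological pressure then controls the sum over all itineraries. The Lyapunov function is a potential built from this estimate.

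The lower bounds need no assumption on the angular flow.

**Theorem 1.2.** *Assume (C1)–(C3). Every invariant probability measure $\pi$ of $X$ satisfies*
$$\liminf_{R\to\infty}\frac{\ln\pi(|x|\ge R)}{\ln R}\ge1-\kappa-p_* .\tag{1.6}$$
*In particular, there is none if $p_*<1-\kappa$. If $\kappa<1$ and $\pi$ exists, then*
$$\liminf_{t\to\infty}\frac{\ln\|\delta_xP_t-\pi\|_{\rm TV}}{\ln t}\ge1-\frac{p_*}{1-\kappa},\qquad x\in\mathbb R^d.\tag{1.7}$$

Next, suppose that $\phi$ satisfies Axiom A and the strong transversality condition, the classical conditions for structural stability. It then has finitely many attractors, each carrying a Sinai–Ruelle–Bowen (SRB) measure [BR75]. For a sink or an attracting closed orbit, this is just its unique invariant probability measure.

**Theorem 1.3.** *Assume (C1)–(C3), and let $\phi$ satisfy Axiom A and strong transversality, with SRB measures $\mu_1,\dots,\mu_l$. Then (T) holds, and:*

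*(a) if $\bar a(\mu_i)<0$ for every $i$, then (S) holds, so Theorem 1.1 applies;*

*(b) if $\bar a(\mu_i)>0$ for some $i$, then $X$ is transient, and for $\kappa>1$ it explodes with positive probability from every starting point.*

Thus the attractors decide recurrence, while the unstable invariant sets decide the rate. For instance, take a polynomial drift of degree at least two as in (a). An arbitrarily small non-degenerate additive noise makes the system uniformly geometrically ergodic, however many solutions of $\dot x=b(x)$ blow up.

Morse–Smale flows satisfy the hypothesis of Theorem 1.3. For them $h=0$, and (1.3) is a minimum over finitely many equilibria and closed orbits. They are open and dense when $d\le3$ [Pe62].

We do not decide the borderline cases $\max_i\bar a(\mu_i)=0$ and $p_*=1-\kappa$. Condition (T) always holds for $d=2$ (Example 4.1), but it cannot be dropped in general (Example 4.4).

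### 1.4. Literature review

Radial tests for ergodicity and its rate appear in [Bh78], [Ve97], [DFG09] and [LS21]. For $\sigma=I$, the integral in [LS21, Theorem 1.1] diverges whenever $\max a>0$. The Wasserstein estimates of [LS21] and [Mo23] assume dissipativity at large distances, which also excludes outward directions. The fluid limit method [DW94], [FMMP08] needs no radial symmetry, but it asks the limiting deterministic dynamics to be stable. If $p_*<\infty$, some orbits of $b_\infty$ escape to infinity.

The closest earlier work concerns stabilization by noise in the plane [Sc93], [GHW11], [AKM12]. Herzog and Mattingly [HM15] treated complex polynomial drifts $z^{m+1}+\cdots$ and found the exact range of finite moments of $\pi$. Their Lyapunov functions are assembled by hand from local pieces. Theorem 1.1 recovers their exponent, though it says nothing about the critical moment itself. We know of no earlier general criterion in higher dimensions, and no earlier form of (1.3).

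Several ingredients are borrowed. The expression $h-\Lambda$ governs escape rates and large deviations in smooth dynamics [BR75], [Yo90], also under small noise [Ki90]. Lemma 2.3 is a non-autonomous relative of the volume lemma of [BR75]. Condition (T) and Lemma 2.2 adapt Mañé's characterization of strong transversality [Ma77] and the quadratic forms of Lewowicz [Le80]. Classifying angular attractors by their mean radial velocity is also used in [DMR24], for a singularity at the origin. The passage from (1.6) to (1.7) is the tail comparison argument of [Ha09].

### 1.5. Organization of the article

Section 2 contains the construction of the Lyapunov function and the proof of Theorem 1.1. That proof takes its lower bounds from Theorem 1.2, which is proved independently in Section 3. Section 4 contains the proof of Theorem 1.3 and examples.

## 2. Ergodicity with respect to the total variation distance

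Conditions (C1)–(C3) are in force from now on. The constants $C,c>0$ may change from line to line, and $|E|$ is the Lebesgue measure of a set $E$.

### 2.1. Auxiliary results

Fix an integer $n\ge1$. Let $g_k$ be the map of the stochastic flow that sends $Y_{kn}$ to $Y_{(k+1)n}$. The maps $g_0,g_1,\dots$ are independent and identically distributed. For $r>0$ put
$$\Delta(g,r)=\sup_{r/2\le|y|\le2r}\Big(\frac{|g(y)-\Phi_n(y)|}{r}+\|Dg(y)-D\Phi_n(y)\|\Big).$$

**Lemma 2.1.** *With constants that may depend on $n$ and $q$:*

*(i) $\mathbb E^y\sup_{t\le n}w(Y_t)^q\le Cw(y)^q$ for all $q\in\mathbb R$;*

*(ii) $\mathbb E\,\Delta(g_0,r)^q\le Cr^{-q\nu/4}$ for all $q\ge1$ and $r\ge1$;*

*(iii) the transition density of $Y$ satisfies $\hat p_n(x,y)\le Cw(y)^{N_1}$ for some $N_1>0$.*

*Proof.* (i) By (1.2), $\ln w(Y_t)$ is an Itô process with bounded coefficients, so its running oscillation on $[0,n]$ has all exponential moments, uniformly in $y$.

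(ii) It suffices to take $q>2d$. Since $\hat b_\infty$ is Lipschitz, (1.2), part (i) and the Burkholder and Gronwall inequalities give
$$\mathbb E|g_0(y)-\Phi_n(y)|^q\le Cw(y)^{q(1-\nu)}.$$
The first variation $J_t$ of the flow solves a linear equation with bounded coefficients, so its moments are bounded uniformly in $y$. The second variation solves the same equation with source terms of size $O(\|J_t\|^2/w(Y_t))$. By (i), $\mathbb E\|D^2g_0(y)\|^q\le Cw(y)^{-q}$.

On the annulus $\{1/2\le|u|\le2\}$, the function $f(u)=r^{-1}(g_0-\Phi_n)(ru)$ thus satisfies $\mathbb E\|f\|_{L^q}^q\le Cr^{-q\nu}$ and $\mathbb E\|f\|_{W^{2,q}}^q\le C$. Now use Hölder's inequality and the interpolation bound $\|f\|_{C^1}\le C\|f\|_{L^q}^{1/4}\|f\|_{W^{2,q}}^{3/4}$.

(iii) The function $(t,y)\mapsto\hat p_t(x,y)$ is a non-negative solution of the forward equation, with mass one. Fix $y_0$, put $\hat c=\hat\sigma\hat\sigma^T$, and substitute
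$$y=y_0+\ell\,\hat c(y_0)^{1/2}u,\qquad t=n+\ell^2s,\qquad \ell=c\,w(y_0)^{-N'} .$$
Take $N'$ large and $c$ small. By (1.2) and (C3), the new equation on $\{|u|\le1,\ -1\le s\le0\}$ is uniformly parabolic with bounded coefficients, uniformly in $y_0$. The local $L^1$–$L^\infty$ estimate [Li96, Chapter VI] gives $\hat p_n(x,y_0)\le C\ell^{-d}\det\hat c(y_0)^{-1/2}$. This is at most a power of $w(y_0)$. ∎

The next lemma is the only place where (T) enters.

**Lemma 2.2.** *Let $\lambda$ be as in (T). There are $c_1\in(0,1]$ and $\varepsilon_1>0$, independent of $n$ and $m$, with the following property. If $\vartheta_0,\dots,\vartheta_m\in S$ and $|\vartheta_{k+1}-\phi_n\vartheta_k|\le\varepsilon_1$ for $k<m$, then the matrices $A_k=e^{-\lambda n}M_n(\vartheta_k)$ satisfy*
$$\sum_{k=0}^m|\zeta_{k-1}-A_k^T\zeta_k|^2\ge c_1^2\sum_{k=0}^{m-1}\big(|\zeta_k|^2+|A_k^T\zeta_k|^2\big)\tag{2.1}$$
*for all $\zeta_0,\dots,\zeta_{m-1}\in\mathbb R^d$, where $\zeta_{-1}=\zeta_m=0$.*

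*Proof.* For $\theta\in S$ and $\xi\in\mathbb R^d$, consider the orbit $\xi_t=e^{\lambda t}M_t(\theta)^{-T}\xi$. Suppose it is bounded on $\mathbb R$. Since $\langle\xi_t,\phi_t\theta\rangle=e^{\lambda t}\langle\xi,\theta\rangle$, we get $\xi\perp\theta$. Then $\xi_t=e^{\lambda t}D\phi_t(\theta)^{-T}\xi$, and (T) forces $\xi=0$.

We claim that, for some $T>0$, every orbit satisfies $\max(|\xi_T|,|\xi_{-T}|)\ge2|\xi_0|$. Otherwise there are orbits $\xi^j$ with $|\xi^j_0|=1$ and $|\xi^j_{\pm j}|<2$. Let $m_j$ be the maximum of $|\xi^j_t|$ over $[-j,j]$, attained at $t_j$. If $m_j$ is bounded along a subsequence, a limit of $\xi^j$ is a bounded non-zero orbit. If $m_j\to\infty$, then $j-|t_j|\to\infty$, because $t\mapsto\ln|\xi_t|$ is uniformly Lipschitz. A limit of $\xi^j_{t_j+\cdot}/m_j$ is again a bounded non-zero orbit. Both cases are impossible.

Define quadratic forms $Q_\theta(\xi)=\int_0^T(|\xi_t|^2-|\xi_{-t}|^2)\,dt$. They depend continuously on $\theta$, and
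$$\frac d{ds}Q_{\phi_s\theta}(\xi_s)=|\xi_{s+T}|^2-2|\xi_s|^2+|\xi_{s-T}|^2\ge2|\xi_s|^2 .$$
Integrating over $[0,n]$, we find $c_0>0$, independent of $n\ge1$, such that
$$Q_{\phi_n\theta}(\xi_n)-Q_\theta(\xi_0)\ge c_0(|\xi_0|^2+|\xi_n|^2).$$
Apply this with $\theta=\vartheta_k$, $\xi_n=\zeta_k$ and $\xi_0=A_k^T\zeta_k$. Choose $\varepsilon_1$ so that $\|Q_\theta-Q_{\theta'}\|\le c_0/2$ when $|\theta-\theta'|\le\varepsilon_1$. Denote the left and right sums in (2.1) by $\Sigma_1$ and $\Sigma_2$. Summing over $k$ and using the Cauchy–Schwarz inequality,
$$\frac{c_0}2\Sigma_2\le\sum_{k=0}^m\big(Q_{\vartheta_k}(\zeta_{k-1})-Q_{\vartheta_k}(A_k^T\zeta_k)\big)\le\sup_\theta\|Q_\theta\|\,(2\Sigma_1\Sigma_2)^{1/2}.$$
This proves (2.1). ∎

**Lemma 2.3.** *Let $A_0,\dots,A_{m-1}$ satisfy (2.1). Let $U_0,\dots,U_m$ be open balls of radius at most one centred at the origin, and let $f_k:U_k\to\mathbb R^d$ be $C^1$ with $\|Df_k-A_k\|\le c_1/2$. Let $E$ be the set of $u_0\in U_0$ whose iterates $u_{k+1}=f_k(u_k)$ lie in $U_{k+1}$ for all $k<m$. Then*
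$$|E|\le C_d\,(m+1)^{d/2}\,(2/c_1)^{d(m+1)}\prod_{k<m}\omega(A_k)^{-1}.$$

*Proof.* Put $D_k=(I+A_kA_k^T)^{1/2}$, so that $\|D_k^{-1}\|\le1$ and $\det D_k\ge\omega(A_k)$. For $u=(u_0,\dots,u_m)\in\prod_kU_k$ define
$$\mathsf G(u)=\big(D_k^{-1}(u_{k+1}-f_k(u_k))\big)_{k<m},\qquad \mathsf Lu=\big(D_k^{-1}(u_{k+1}-A_ku_k)\big)_{k<m}.$$
Inequality (2.1) says exactly that $\mathsf L\mathsf L^T\ge c_1^2I$. Also, $\|D\mathsf G-\mathsf L\|\le c_1/2$.

Let $\Pi$ be the orthogonal projection onto the $d$-dimensional space $\ker\mathsf L$. All singular values of the linear map $(\Pi,\mathsf L)$ are at least $c_1$. Hence $\Psi=(\Pi,\mathsf G)$ is injective on the convex set $\prod_kU_k$, and
$$|\det D\Psi|\ge(c_1/2)^{d(m+1)}.$$
The map $\Theta(u)=(u_0,\mathsf G(u))$ has a block triangular derivative, with determinant $\prod_k\det D_k^{-1}$.

For $u_0\in E$, let $u(u_0)$ be its orbit, and put $\Xi(u_0)=\Pi u(u_0)$. Since $\mathsf G$ vanishes on orbits, $\Xi$ is injective. Differentiating $\Theta(u(u_0))=(u_0,0)$ shows that $D\Psi\,(D\Theta)^{-1}$ is block triangular, with diagonal blocks $D\Xi$ and $I$. Therefore
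$$|\det D\Xi|\ge(c_1/2)^{d(m+1)}\prod_{k<m}\omega(A_k).$$
As $\Xi(E)$ lies in a $d$-dimensional ball of radius $\sqrt{m+1}$, the change of variables formula completes the proof. ∎

Given $\eta>0$, call step $k$ *good* if $Y_{kn}\ne0$ and $\Delta(g_k,|Y_{kn}|)\le\eta$, and *bad* otherwise. Let $G_m$ be the event that steps $0,\dots,m-1$ are good. The following is the main estimate.

**Proposition 2.4.** *Assume (T). Let $K$ be trapping, and let $p\in\mathbb R$ satisfy $\mathcal P_K(p)<0$. Put $\Gamma_r=\{y:\ r\le|y|\le2r,\ y/|y|\in K\}$. Then there are $n$, $\eta$ and $C$ such that*
$$\int_{\Gamma_r}\mathbb E^y\big[|Y_{mn}|^p;\,G_m\big]\,dy\le Cr^{p+d}e^{-m},\qquad r>0,\ m\ge0 .$$

*Proof.* **Step 1: the pressure.** Choose $\lambda$ as in (T) with $d\lambda\le|\mathcal P_K(p)|/2$, and take $c_1,\varepsilon_1$ from Lemma 2.2. Choose $n$ so large that
$$4e^{|p|+1}(2/c_1)^d\,e^{n\mathcal P_K(p)/2}\le e^{-2}.\tag{2.2}$$
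Put $A(\theta)=e^{-\lambda n}M_n(\theta)$ and $\psi(\theta)=p\ln|\Phi_n(\theta)|-\ln\omega(A(\theta))$.

Let $\mu'$ be a $\phi_n$-invariant probability measure on $K$. Its average $\mu=n^{-1}\int_0^n(\phi_t)_*\mu'\,dt$ is invariant for the flow. We have $h_{\mu'}(\phi_n)=nh(\mu)$ and $\int\ln|\Phi_n|\,d\mu'=n\bar a(\mu)$. Submultiplicativity of $\omega$ and (1.5) give $\int\ln\omega(A)\,d\mu'\ge n(\Lambda(\mu)-d\lambda)$. By the variational principle [Wa82, Theorem 9.10], the topological pressure of $\psi$ for $\phi_n|_K$ is at most $n\mathcal P_K(p)/2$.

**Step 2: the small constants.** Let $\varepsilon\le\min(1/20,\varepsilon_1/4)$ be a small number, to be fixed in Step 4 in terms of $n$ and $c_1$. Choose $\delta\le\varepsilon$ so that $|\theta-\theta'|\le2\delta$ implies
$$|\phi_n\theta-\phi_n\theta'|\le\varepsilon,\qquad\big|\ln|\Phi_n\theta|-\ln|\Phi_n\theta'|\big|\le\varepsilon/2 .$$
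By the definition of pressure, there are $j\ge1$ and a maximal $(j,\delta)$-separated set $\mathcal E\subseteq K$ for $\phi_n$ with
$$\sum_{\vartheta\in\mathcal E}\exp\sum_{k<j}\psi(\phi_{kn}\vartheta)\le e^{j(n\mathcal P_K(p)/2+1)}.\tag{2.3}$$
Choose $\eta'\le\varepsilon/2$ smaller than the distance from $\phi_n(K)$ to $S\setminus K$. We also take it so small that every $\eta'$-pseudo-orbit of $\phi_n$ of length at most $j$ stays within $\delta$ of the orbit of its first point.

Write $Y_{kn}=e^{\rho_k}\theta_k$ with $\theta_k\in S$. Finally, choose $\eta\le\varepsilon$ so that a good step $k$ implies
$$|\theta_{k+1}-\phi_n\theta_k|\le\eta',\qquad\big|\rho_{k+1}-\rho_k-\ln|\Phi_n\theta_k|\big|\le\eta'.$$

**Step 3: coding.** Fix the maps $g_0,\dots,g_{m-1}$, and let $y\in\Gamma_r$ be a starting point for which $G_m$ occurs. Then all $\theta_k$ lie in $K$. By maximality of $\mathcal E$, there is a sequence $\vartheta_0,\dots,\vartheta_m$ with $|\theta_k-\vartheta_k|\le2\delta$, obtained by concatenating orbit segments of length $j$ that start in $\mathcal E$. The last segment may be truncated.

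Put $i_k=\lfloor\rho_k/\varepsilon\rfloor$ and $z_k=e^{\varepsilon i_k}\vartheta_k$. We call $(z_0,\dots,z_m)$ a *code* of $y$. Step 2 gives
$$|Y_{kn}-z_k|\le4\varepsilon|z_k|,\qquad|\vartheta_{k+1}-\phi_n\vartheta_k|\le4\varepsilon,\qquad\big|\varepsilon(i_{k+1}-i_k)-\ln|\Phi_n\vartheta_k|\big|<2\varepsilon,\tag{2.4}$$
and also
$$|Y_{mn}|^p\le Cr^pe^{|p|m}\prod_{k<m}|\Phi_n\vartheta_k|^p .\tag{2.5}$$
The number of values of $i_0$ is bounded independently of $r$. By (2.4), each sequence $(\vartheta_k)$ thus belongs to at most $C4^m$ codes.

**Step 4: the volume of one code.** Take a code of some $y$ as above. The ball $\{|y'-z_k|<5\varepsilon|z_k|\}$ lies in the annulus that defines $\Delta(g_k,|Y_{kn}|)$. So $\|Dg_k-D\Phi_n\|\le\eta$ on this ball.

On the ball use the coordinate $u=e^{-\lambda nk}(y'-z_k)/|z_k|$. In these coordinates $g_k$ becomes a map $f_k$ with
$$Df_k=e^{-\lambda n}\frac{|z_k|}{|z_{k+1}|}Dg_k .$$
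The function $D\Phi_n$ is smooth and homogeneous of degree zero, so (2.4) yields $\|Df_k-A(\vartheta_k)\|\le C_n\varepsilon$. Fix $\varepsilon$ so that $C_n\varepsilon\le c_1/2$. By Lemmas 2.2 and 2.3, the starting points with this code have measure at most
$$Cr^d(m+1)^{d/2}(2/c_1)^{dm}\prod_{k<m}\omega(A(\vartheta_k))^{-1}.$$

Multiply by (2.5) and sum over the codes. Using (2.3) and then (2.2), we obtain
$$\int_{\Gamma_r}|Y_{mn}|^p1_{G_m}\,dy\le Cr^{p+d}(m+1)^{d/2}\Big(4e^{|p|}(2/c_1)^de^{n\mathcal P_K(p)/2+1}\Big)^m\le Cr^{p+d}e^{-m}.$$
This holds for every realization of the maps $g_k$, and it remains to take expectations. ∎

### 2.2. Proof of Theorem 1.1

**Proposition 2.5.** *Assume (T), and let $p>0$ satisfy $\mathcal P(p)<0$. Then there are a smooth function $\mathcal V\ge1$, a closed ball $\mathbb B$ and constants $\epsilon,N_0,c,C>0$ such that*
$$cw^p\le\mathcal V\le Cw^{N_0},\qquad\mathcal{LV}\le-\epsilon w^{\kappa-1}\mathcal V+C1_{\mathbb B}.\tag{2.6}$$

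*Proof.* Take $n,\eta$ from Proposition 2.4 with $K=S$. If step $0$ from $x$ is good, then $|Y_n|/|x|$ lies between two positive constants. Apply the Markov property at time $n$, Lemma 2.1(iii) and Proposition 2.4. With $N_0=N_1+d+p$, this gives
$$\mathbb E^x\big[|Y_{mn}|^p;\,G_m\big]\le Cw(x)^{N_0}e^{-m},\qquad m\ge0,\ |x|\ge1.\tag{2.7}$$
By Lemma 2.1(ii), the probability of a bad step from $y$ decays faster than any power of $|y|$. The Cauchy–Schwarz inequality and Lemma 2.1(i) then give
$$\mathbb E^y\big[w(Y_n)^{N_0};\ \text{step }0\text{ is bad}\big]\le C|y|^{p-1},\qquad|y|\ge1.\tag{2.8}$$

For $R_0\ge1$ and $J\in\mathbb N$ define $\tau=\min\{m\ge0:|Y_{mn}|<R_0\}$ and
$$U_J(x)=\mathbb E^x\sum_{m<\tau\wedge J}2^m|Y_{mn}|^p,\qquad H_J=\sup_x\frac{U_J(x)}{w(x)^{N_0}}.$$
By Lemma 2.1(i), $H_J$ is finite. Split the sum at the first bad step and apply the Markov property just after it. For $|x|\ge R_0$ we get
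$$U_J(x)\le\sum_m2^m\mathbb E^x\big[|Y_{mn}|^p;G_m\big]+\sum_m2^{m+1}\mathbb E^x\big[U_J(Y_{(m+1)n});\ G_m,\ m<\tau,\ \text{step }m\text{ is bad}\big].$$
On $\{m<\tau\}$ we have $|Y_{mn}|^{p-1}\le|Y_{mn}|^p/R_0$. So (2.7) and (2.8) imply $H_J\le C+CH_J/R_0$, with $C$ independent of $J$ and $R_0$. Fix $R_0\ge2C$ and let $J\to\infty$. This yields
$$\mathbb E^x\sum_{m<\tau}2^m|Y_{mn}|^p\le Cw(x)^{N_0}.\tag{2.9}$$

Let $T\le n\tau$ be the time at which $Y$ hits $\{|y|\le R_0\}$. Put $\epsilon=(\ln2)/n$ and
$$V(x)=\mathbb E^x\int_0^Te^{\epsilon t}w(Y_t)^p\,dt .$$
By (2.9) and Lemma 2.1(i), $V\le Cw^{N_0}$. Since $\ln w(Y_t)$ has bounded coefficients, with probability at least $1/2$ it moves by less than $1/10$ during a fixed short time. Hence $V\ge cw^p$ on $\{|x|\ge2R_0\}$.

Let $\mathcal G_R$ be the Green operator of $Y$ on the annulus $\{R_0<|y|<R\}$. Then $V$ is the increasing limit, as $R,J\to\infty$, of the smooth functions $V_{R,J}=\sum_{k<J}\epsilon^k\mathcal G_R^{k+1}w^p$. They satisfy $\hat{\mathcal L}V_{R,J}=-w^p-\epsilon V_{R,J-1}$. Therefore
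$$\hat{\mathcal L}V=-w^p-\epsilon V\quad\text{on }\{|y|>R_0\}$$
in the sense of distributions. By ellipticity, $V$ has a smooth version there. Let $\mathcal V\ge1$ be a smooth function that equals a large multiple of this version outside $\mathbb B=\{|x|\le3R_0\}$. Since $\mathcal L=w^{\kappa-1}\hat{\mathcal L}$, it satisfies (2.6). ∎

*Proof of Theorem 1.1.* By (1.4), Proposition 2.5 applies to every $p\in(0,p_*)$. By (F1), $X$ is non-explosive and recurrent. Part (a) now follows from Theorem 1.2.

For (b), take $p\in(1-\kappa,p_*)$. As $w\le C\mathcal V^{1/p}$, (2.6) gives
$$\mathcal{LV}\le-c\mathcal V^\alpha+C1_{\mathbb B},\qquad\alpha=1-\frac{1-\kappa}p .$$
By (F2), $\pi$ exists and $\|\delta_xP_t-\pi\|_{\rm TV}=o(t^{1-p/(1-\kappa)})$. Let $p\uparrow p_*$ and combine this with (1.7).

For (c), we have $w^{\kappa-1}\ge1$, so (F3) applies to $\mathcal V$. If $\kappa>1$, put $\beta=(\kappa-1)/N_0$ and $\mathcal W=2-\mathcal V^{-\beta}\in[1,2]$. Concavity and the bound $w^{\kappa-1}\ge c\mathcal V^\beta$ give
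$$\mathcal{LW}\le\beta\mathcal V^{-\beta-1}\mathcal{LV}\le-c\mathcal W+C1_{\mathbb B}.$$
Since $\mathcal W$ is bounded, (F3) gives uniform convergence.

In both cases, (2.6) and (F4) show that $\int w^{p+\kappa-1}d\pi<\infty$ for all $p\in(0,p_*)$. Markov's inequality and (1.6) give the tail exponent. ∎

## 3. Lower bounds

In this section $n=1$. We show that enough noisy trajectories follow the typical orbits of any measure with $\bar a>0$. This is possible because the relative size of the noise decays exponentially along such orbits.

**Proposition 3.1.** *Let $\mu$ be an invariant probability measure of the flow that is ergodic for $\phi_1$, with $\bar a=\bar a(\mu)>0$. For every small $\varepsilon>0$ there are $r,c,C>0$ such that, for all large integers $m$,*
$$\int_{|y|\le2r}\mathbb P^y(Y_m\in\mathcal A_m)\,dy\ge c\,e^{-m(\Lambda(\mu)-h(\mu)+7d\varepsilon)},$$
*where $\mathcal A_m=\{y:\ |\ln|y|-\bar am|\le\varepsilon m+C\}$.*

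*Proof.* **Step 1: typical orbits.** Let $\chi_i$ be the Lyapunov exponents of $M_1$. Take $\varepsilon$ so small that $\chi_i\le-6\varepsilon$ whenever $\chi_i<0$, and $\nu(\bar a-\varepsilon)>20\varepsilon$.

We use the Oseledets–Pesin reduction theorem [KH95, Theorem S.2.10]. It provides measurable invertible matrices $H(\theta)$ such that $H(\phi_1\theta)^{-1}M_1(\theta)H(\theta)$ is block diagonal. The singular values of its $i$-th block lie in $[e^{\chi_i-\varepsilon},e^{\chi_i+\varepsilon}]$, and $k^{-1}\ln\|H(\phi_k\theta)^{\pm1}\|\to0$ almost everywhere. Together with Birkhoff's theorem, this gives $L\ge1$ and a set $Z$ with $\mu(Z)\ge1/2$ on which, for all $k\ge0$,
$$\|H(\phi_k\theta)^{\pm1}\|\le Le^{\varepsilon k},\qquad\big|\ln|\Phi_k\theta|-\bar ak\big|\le\varepsilon k+\ln L .$$

Katok's entropy formula [Ka80, Theorem 1.1] expresses $h(\mu)$ as the growth rate of the number of Bowen balls needed to cover a set of measure $1/2$. So there is $\delta_0>0$ such that, for all large $m$, the set $Z$ contains an $(m,\delta_0)$-separated subset $Z_m$ with at least $e^{m(h(\mu)-\varepsilon)}$ points.

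**Step 2: charts.** Fix $\theta\in Z$. Put $z_k=r\Phi_k\theta$ and $H_k=H(\phi_k\theta)$. For a small $\delta>0$, consider the event
$$\Omega_\theta=\{\Delta(g_k,|z_k|)\le\delta^2e^{-5\varepsilon k}\ \text{ for all }k\ge0\}.$$
We have $|z_k|\ge rL^{-1}e^{(\bar a-\varepsilon)k}$. By Lemma 2.1(ii) and Markov's inequality, $\mathbb P(\Omega_\theta)\ge1/2$ once $r$ is large, depending on $\delta$ but not on $\theta$.

Write $u=(u^+,u^-)$, where $u^+$ collects the blocks with $\chi_i\ge0$. On the box $\mathcal Q=\{|u^+|\le\delta,\ |u^-|\le\delta\}$ use the charts
$$y=z_k+|z_k|e^{-4\varepsilon k}H_ku,\qquad\text{so that}\quad|y-z_k|\le2L\delta e^{-3\varepsilon k}|z_k|.\tag{3.1}$$
In these charts $g_k$ takes the form $u\mapsto A_ku+f_k(u)$, where
$$A_k=e^{4\varepsilon}H_{k+1}^{-1}M_1(\phi_k\theta)H_k=A_k^+\oplus A_k^-.$$
By Step 1,
$$\|(A_k^+)^{-1}\|\le e^{-3\varepsilon},\qquad\|A_k^-\|\le e^{-\varepsilon},\qquad\omega(A_k)\le e^{\Lambda(\mu)+5d\varepsilon}.$$
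On $\Omega_\theta$ we have $|f_k(0)|\le CLe^{5\varepsilon k}\cdot\delta^2e^{-5\varepsilon k}$. By (3.1), on $\mathcal Q$ we also have
$$\|Df_k\|\le CL^2e^{2\varepsilon k}\big(\delta^2e^{-5\varepsilon k}+L\delta e^{-3\varepsilon k}\big)\le CL^3\delta .$$
Hence we can fix $\delta$ so small that $8L\delta<\min(\delta_0,1)$ and, on $\mathcal Q$,
$$|f_k|\le(1-e^{-\varepsilon})\delta,\qquad\omega(A_k+Df_k)\le e^{\Lambda(\mu)+6d\varepsilon}.\tag{3.2}$$

**Step 3: volume.** Work on $\Omega_\theta$, and prescribe vectors $\alpha^-$ and $\alpha^+$ of norm at most $\delta$. Define a map $(u_k)\mapsto(\tilde u_k)$ on $\mathcal Q^{m+1}$ by $\tilde u_0^-=\alpha^-$, $\tilde u_m^+=\alpha^+$ and, for $k<m$,
$$\tilde u_{k+1}^-=A_k^-u_k^-+f_k^-(u_k),\qquad\tilde u_k^+=(A_k^+)^{-1}\big(u_{k+1}^+-f_k^+(u_k)\big).$$
By (3.2), it maps $\mathcal Q^{m+1}$ into itself. Brouwer's theorem gives a fixed point, which is an orbit in $\mathcal Q$ with $u_0^-=\alpha^-$ and $u_m^+=\alpha^+$.

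Thus, for fixed $u_0^-$, the map $u_0^+\mapsto u_m^+$ sends the points whose orbit stays in $\mathcal Q$ onto the ball of radius $\delta$. Its Jacobian is a minor of a product of the matrices $A_k+Df_k$. By (3.2), it is at most $e^{m(\Lambda(\mu)+6d\varepsilon)}$.

Let $E_\theta$ be the set of starting points $y$ with $|Y_k-z_k|\le2L\delta|z_k|$ for all $k\le m$. The area formula and Fubini's theorem give
$$|E_\theta|\ge ce^{-m(\Lambda(\mu)+6d\varepsilon)}\quad\text{on }\Omega_\theta,$$
with $c$ independent of $\theta$ and $m$.

For $y\in E_\theta$ we have $|y|\le2r$ and $Y_m\in\mathcal A_m$, for a suitable $C$. The direction of $Y_k$ is within $4L\delta$ of $\phi_k\theta$. So, for each realization of the noise, the sets $E_\theta$, $\theta\in Z_m$, are disjoint. Sum over $Z_m$ and take expectations. ∎

*Proof of Theorem 1.2.* We may assume $p_*<\infty$. Let $\pi$ be an invariant probability measure. The measure $\hat\pi=w^{\kappa-1}\pi$ solves $\hat{\mathcal L}^*\hat\pi=0$, so it has a smooth, strictly positive density. By the parabolic maximum principle, $\hat\pi$ dominates its own evolution under $Y$ killed outside any ball. Letting the ball grow, we get $\hat\pi(A)\ge\int\mathbb P^y(Y_t\in A)\,\hat\pi(dy)$ for all Borel sets $A$.

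Let $\mu$ be ergodic for the flow, with $\bar a>0$. It is ergodic for $\phi_{t_0}$ for some $t_0>0$ [PS71]. Replacing $(b,\sigma)$ by $(t_0b,\sqrt{t_0}\,\sigma)$ changes neither $\pi$ nor $(\Lambda-h)/\bar a$, so we may assume $t_0=1$. Proposition 3.1 gives
$$\pi(\mathcal A_m)\ge c\exp\Big(m\big[(1-\kappa)\bar a-\Lambda(\mu)+h(\mu)-(7d+|1-\kappa|)\varepsilon\big]\Big).$$
For large $R$, take the least $m$ with $\mathcal A_m\subseteq\{|y|\ge R\}$. Then $m\sim\ln R/(\bar a-\varepsilon)$. Letting $R\to\infty$, then $\varepsilon\to0$, and optimizing over $\mu$, we obtain (1.6). For a finite measure, (1.6) is impossible if $p_*<1-\kappa$.

Now let $\kappa<1$ and $q>1-\kappa$. By (1.2), $\mathcal Lw^q\le Cw^{q-(1-\kappa)}$. After stopping on leaving a large ball, Itô's formula and Jensen's inequality show that $f(t)=\mathbb E^xw(X_t)^q$ satisfies
$$f(t)\le w(x)^q+C\int_0^tf(s)^{1-(1-\kappa)/q}ds .$$
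Comparing with the corresponding differential equation and removing the stopping, we get $\mathbb E^xw(X_t)^q\le C_x(1+t)^{q/(1-\kappa)}$. With $R_t=t^{(1+\varepsilon)/(1-\kappa)}$, it follows that
$$\|\delta_xP_t-\pi\|_{\rm TV}\ge\pi(|y|\ge R_t)-\mathbb P^x(|X_t|\ge R_t)\ge R_t^{1-\kappa-p_*-o(1)}-C_xt^{-q\varepsilon/(1-\kappa)}.$$
For $q$ large, the last term is negligible. Letting $\varepsilon\to0$ proves (1.7). ∎

## 4. Structurally stable angular flows

### 4.1. Proof of Theorem 1.3

We first record a transience criterion that does not use Axiom A.

**Proposition 4.1.** *Assume (T), and suppose that $\mathcal P_K(-p)<0$ for some trapping $K$ and some $p>0$. Then $X$ is transient. If $\kappa>1$, it explodes with positive probability from every starting point.*

*Proof.* Let $Y_0$ be uniformly distributed on $\Gamma_r$. By Proposition 2.4,
$$\mathbb E\big[|Y_{mn}|^{-p};G_m\big]\le Cr^{-p}e^{-m}.$$
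By Lemma 2.1(ii), a step from $y\ne0$ is bad with probability at most $C|y|^{-p}$. So the probability that some step is bad is at most $Cr^{-p}$, which is below $1/2$ for large $r$. Moreover, Lemma 2.1(i) gives
$$\mathbb E\sum_m2^m1_{G_m}\sup_{mn\le t\le(m+1)n}w(Y_t)^{-p}<\infty .$$
Thus $|Y_t|\to\infty$ exponentially fast with positive probability. As the transition density of $Y$ is positive, this is true from every starting point, and $X$ is transient. For $\kappa>1$, the lifetime $\int_0^\infty w(Y_t)^{1-\kappa}dt$ is finite on this event. ∎

*Proof of Theorem 1.3.* Under Axiom A, each $\theta\in S$ lies on the stable manifold of one non-wandering orbit and on the unstable manifold of another. Vectors tangent to the stable manifold, and $v(\theta)$ itself, have bounded forward images. The tangent space of the unstable manifold is spanned by $v(\theta)$ and by vectors whose backward images are $O(e^{-\lambda_0|t|})$, where $\lambda_0>0$ does not depend on $\theta$. By strong transversality, these two kinds of vectors span $T_\theta S$.

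Let $0<\lambda<\lambda_0$, and suppose that $e^{\lambda t}|D\phi_t^{-T}\xi|$ is bounded. The pairing $\langle D\phi_t^{-T}\xi,D\phi_tu\rangle=\langle\xi,u\rangle$ does not depend on $t$. Let $t\to+\infty$ for vectors $u$ of the first kind, and $t\to-\infty$ for those of the second. We find that $\xi$ is orthogonal to both kinds, so $\xi=0$. This proves (T).

Every ergodic measure is carried by one of finitely many basic sets. On a basic set, $\Lambda(\mu)$ is the integral of a continuous function. The entropy is upper semicontinuous because the flow is $C^\infty$ [Ne89]. By [BR75], the function $h-\Lambda$ is negative on a basic set that is not an attractor, and on an attractor it vanishes only at the SRB measure. For equilibria these facts are immediate.

In case (a), choose $\varepsilon>0$ with $\bar a(\mu_i)<-\varepsilon$ for all $i$. On each basic set, the invariant measures with $\bar a\ge-\varepsilon$ form a compact set, on which $h-\Lambda\le-c<0$. Hence
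$$\mathcal P(p)\le\max\big(-p\varepsilon,\ -c+p\|a\|_\infty\big)<0$$
for small $p>0$, which is (S).

In case (b), take a trapping neighbourhood $K$ whose maximal invariant set is the attractor of $\mu_i$. The same argument, with $-a$ in place of $a$, gives $\mathcal P_K(-p)<0$ for small $p>0$. Proposition 4.1 completes the proof. ∎

### 4.2. Examples

In all examples, $\sigma=I$ and $\kappa>-1$.

**Example 4.1 (the plane).** Let $d=2$, so that the angular flow is $\dot\theta=v(\theta)$ on the circle. If $v(\theta)\ne0$, then $|D\phi_t(\theta)^{-T}\xi|=|\xi|\,|v(\theta)|/|v(\phi_t\theta)|$ is bounded below. If $v(\theta)=0$, the supremum in (T) is finite only for $\lambda=v'(\theta)$. This excludes countably many $\lambda>0$, so (T) always holds.

Suppose that $v$ has zeros, all of them simple. Then (S) says that $a<0$ at every zero with $v'<0$. In that case
$$p_*=\min\{v'(\theta)/a(\theta):\ v(\theta)=0,\ a(\theta)>0\}.$$
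For $b(z)=z^{m+1}$ plus lower order terms in $z$ and $\bar z$, we have $a=\cos m\theta$ and $v=\sin m\theta$. Thus $p_*=m$ and $\pi(|z|\ge R)=R^{-2m+o(1)}$, in agreement with [HM15].

**Example 4.2 (one escaping ray).** Let $e$ be a unit vector and, for large $|x|$,
$$b(x)=|x|^{\kappa-2}\big(2\langle x,e\rangle x-|x|^2e\big).$$
The angular flow has a sink at $-e$, where $a=-1$. It has a source at $e$, where $a=1$ and all $d-1$ exponents equal one. So $p_*=d-1$.

For $\kappa<1$, the process is null recurrent if $d+\kappa<2$. If $d+\kappa>2$, it is ergodic, and
$$\|\delta_xP_t-\pi\|_{\rm TV}=t^{-(d+\kappa-2)/(1-\kappa)+o(1)}.$$
For $\kappa=0$, the drift has unit length and points outwards on a whole half-space, yet the rate is $t^{2-d+o(1)}$ for $d\ge3$. For $\kappa=2$, we obtain the $d$-dimensional analogue of $z^2$. It is uniformly geometrically ergodic, with $\pi(|x|\ge R)=R^{-d+o(1)}$.

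**Example 4.3 (a chain of saddles).** Let $b(x)=|x|^2Ax+\langle Dx,x\rangle x$ plus terms of degree at most two. Here $A=\operatorname{diag}(\alpha_i)$ with $\alpha_1>\dots>\alpha_d$, and $D=\operatorname{diag}(\beta_i)$. The angular flow is Morse–Smale, with equilibria $\pm e_i$ and sinks $\pm e_1$, and $a(\pm e_i)=\alpha_i+\beta_i$.

If $\alpha_1+\beta_1>0$, the process explodes with positive probability. If $\alpha_1+\beta_1<0$, it is uniformly geometrically ergodic, whatever happens on the other axes. In that case $\pi(|x|\ge R)=R^{-2-p_*+o(1)}$, where
$$p_*=\min_{i:\ \alpha_i+\beta_i>0}\frac{\sum_{j<i}(\alpha_j-\alpha_i)}{\alpha_i+\beta_i}.$$

**Example 4.4 (condition (T) cannot be dropped).** We use the classical attracting figure eight. Put $H=x_2^2/2-x_1^2/2+x_1^4/4$, and consider the planar field $\nabla^\perp H-H\nabla H$. Modify it for large $H$ so that it extends to a field $v$ on the two-sphere with a hyperbolic source at infinity.

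Every orbit, apart from three sources, tends to $\{H=0\}$. This set consists of a hyperbolic saddle and two homoclinic loops. So there are exactly four ergodic measures, and all have $h=0<\Lambda$.

Take $d=3$, $\kappa=1$, $F(\theta)=v(\theta)+\theta$, and $b=b_\infty$ outside a ball. Then $\mathcal P(p)=p-\min\Lambda$, so (S) holds. However, $\langle x,b(x)\rangle=|x|^2$ for large $|x|$, and $X$ is transient.
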